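\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\pp}{\mathbb P}\newcommand{\ee}{\mathbb E}\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}\newcommand{\zz}{\mathbb Z}\newcommand{\I}{\mathrm i}
\newcommand{\ep}{\varepsilon}\newcommand{\wt}{\widetilde}
\newcommand{\cS}{\mathcal S}\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}
\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\UC}{\mathrm{UC}}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\re}{Re}

\begin{document}

\title{How does an interface grow between two walls?}
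\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An exact formula is obtained for the law at any time of the totally asymmetric simple exclusion process (TASEP) on a finite interval with open boundaries, started from an arbitrary configuration. It is a contour integral of a Pfaffian. The initial and final height profiles enter through scattering matrices, which are computed from the hitting times of a random walk that crosses the interval back and forth and makes a signed jump at each end. A determinantal version holds in all three phases of the model.

The hitting times pass to the 1:2:3 scaling limit. For positive boundary parameters this constructs the KPZ fixed point on an interval, as a Markov process with explicit transition probabilities, and proves that open TASEP converges to it from any upper semicontinuous initial data.
\end{abstract}

\maketitle

\section{Introduction and main results}

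\subsection{Motivation}

In \emph{open TASEP}, particles enter a row of $\ell$ sites from the left at rate $\alpha$, hop to the right at rate $1$, and leave from the last site at rate $\beta$. Each site holds at most one particle. We will work with the associated interface. A \emph{height function} is a map $f:\{0,\dots,\ell\}\to\zz$ with increments $\pm1$ and $f(0)$ even; the up-steps are the particles. If $x$ is a local maximum of $f$, endpoints allowed, let $f^x$ be $f$ lowered by $2$ at $x$. The height process $h_t$ has generator
\begin{equation}\label{gen}
\mathcal LG(f)=\sum_{x\text{ local max of }f}r_x\big(G(f^x)-G(f)\big),
\end{equation}
with $r_0=\alpha$, $r_\ell=\beta$ and $r_x=1$ otherwise. The problem is to find the law of $h_t$ given $h_0$, and its limit when $t$ is of order $\ell^{3/2}$.

Without the two boundaries the answer is known. On the line, Sch\"utz \cite{Sch} found the transition probabilities, and Matetski, Quastel and Remenik \cite{MQR} took their limit to construct the KPZ fixed point. On a ring there are the formulas of Priezzhev \cite{Pri}, Prolhac \cite{Pro1} and Baik and Liu \cite{BL}; Baik, Liao and Liu \cite{BLL} have recently obtained the limit for general initial data. With a single boundary there are Pfaffian formulas, and X.~Zhang \cite{Zha} constructed the half-space fixed point. Directed landscapes are now available on the ring \cite{ACS} and the half-line \cite{DZ} as well.

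The interval has lagged behind, although its stationary measure has been known since \cite{DEHP}. The Bethe ansatz gives information on the spectrum \cite{GE,CN,GP}, and there is a formula for the long time cumulants of the current \cite{LM}; see the review \cite{Pro2}. The stationary measures that a KPZ fixed point on an interval should have were identified in \cite{BLD,BWW}. But we know of no earlier formula for the transition probabilities of open TASEP with general $\ell$, or for those of its scaling limit. In this article we give both.

The idea we use comes from Quastel and Remenik \cite{QR}. They showed that the probability that the Airy$_2$ process stays below a curve depends on the curve only through a \emph{Brownian scattering operator}, obtained by evaluating free waves at the time when a Brownian motion first hits it. Stopping at the curve makes sense of waves which could not otherwise be propagated, and it survives passage to limits. The same mechanism was later found in TASEP on the line \cite{MQR} and on the ring \cite{BLL}. What has to be discovered on an interval is the right walk. It turns out to run back and forth over the profile, making a geometric jump at each turn, and it carries the product of the signs of these jumps. Because of the signs its scattering matrix is antisymmetric, and this is the source of the Pfaffian.

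\subsection{Hitting times and the law of open TASEP}\label{sec:exact}

Assume for now that $\alpha,\beta\in(\frac12,1]$, and put
\[a=2\alpha-1,\qquad b=2\beta-1,\qquad L=2\ell+2,\qquad j^*=2\ell+1-j.\]
Extend each height function to $\zz$ by $f(j+L)=f(j)=f(j^*)$, so that one period reads $f(0),\dots,f(\ell),f(\ell),\dots,f(0)$. The passage from time $j$ to time $j+1$ is called \emph{step $j$}. It is a \emph{jump} if $j\equiv\ell$ or $j\equiv2\ell+1$ modulo $L$, and we set $c_j=b$ or $c_j=a$ respectively. All other steps are \emph{simple}, and have $c_j=1$.

Let $S$ be the walk with independent increments which moves by $\pm1$ with equal probabilities on simple steps, and on a jump with parameter $c$ moves by
\[\pm2k\quad\text{with probability}\quad\tfrac12(1-\varrho)\varrho^{k-1},\qquad k\ge1,\qquad\varrho=\tfrac{1-c}{1+c}.\]
We write $\ee_{j,n}$ for the walk started at $S_j=n$, always with $n\equiv f(j)$ mod $2$. Let $\sigma_j$ be the product of the signs of the jumps made between the start and time $j$.

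Next we introduce the free waves. Let
\[T(y)=\frac{1+y}{1-y},\qquad\varphi_c(y)=\frac{c(1+c)y}{c^2-y^2},\qquad Z(y)=\frac{(1-y^2)^\ell}{\varphi_a(y)\varphi_b(y)}.\]
If $\xi$ is a jump with parameter $c$ and $y\in\I\rr$, then $\varphi_c=\ee[\operatorname{sgn}(\xi)T^{\xi/2}]$. Define rational functions $m_{j,n}(y)$ by $m_{0,n}=T^{n/2}$ and
\[m_{j+1,n\pm1}=(1\pm y)\,m_{j,n}\ \text{ on simple steps},\qquad m_{j+1,n}=m_{j,n}/\varphi_{c_j}\ \text{ on jumps}.\]
Then $m_{j+L,n}=Z\,m_{j,n}$, and $\sigma_jm_{j,S_j}(y)$ is a martingale when $y$ is imaginary and nonzero.

For $0<|z|<1$ the equation $Z(y)=z$ has $2\ell+4$ roots. They form a set $Y=-Y$, and none is imaginary because $|Z|\ge1$ on $\I\rr$. Let $Y_+$ consist of the $\ell+2$ roots with positive real part. We call $z$ \emph{regular} if $0<|z|<1$ and the roots are simple; this excludes only finitely many points of the punctured disc. For $\eta\in Y_+$ we have $|T(\eta)|>1$, and the wave $m_{j,n}(\eta)$ may grow too fast in $n$ to be integrated against even one jump. But it is bounded below the graph of $f$, so it can be evaluated at a hitting time.

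\begin{defn}\label{def:S}
Let $\tau_k=\min\{j\ge k:S_j\le f(j)\}$ and $M_k=\sigma_{\tau_k}m_{\tau_k,S_{\tau_k}}(\eta)$, with $M_k=0$ if $\tau_k=\infty$. The \emph{scattering matrix} of $f$ is indexed by $\eta,\eta'\in Y_+$ and given by
\begin{equation}\label{S}
\cS_f(\eta,\eta')=\sum_nm_{2\ell+1,n}(\eta')\,\ee_{0,n}[M_0-M_{\ell+1}]-\sum_nm_{\ell,n}(\eta')\,\ee_{\ell+1,n}[M_{\ell+1}-M_L].
\end{equation}
We also define
\begin{equation}\label{E}
\cE_f(z)=\exp\bigg(\frac14\sum_{k\ge1}\frac{z^k}k\,\ee_{0,0}\Big[\sigma_{kL}\max_{0\le j\le kL}\big(f(j)-S_j\big);\,S_{kL}=0\Big]\bigg).
\end{equation}
\end{defn}

The terms in \eqref{S} vanish for $n>\max f+\ell$ and decay geometrically as $n\to-\infty$. It is not apparent from \eqref{S} that $\cS_f$ is antisymmetric; this is part of Lemma \ref{lem:graph}. Finally, set
\[\mathsf e(z)=\frac14\Big(\sum_{\eta\in Y_+}\eta-\ell-a-b\Big),\qquad\Lambda_t(\eta)=\frac{2e^{-t\eta/2}}{(1+\eta)^2\varphi_a(\eta)Z'(\eta)}.\]

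\begin{thm}\label{thm:exact}
Let $\ell\ge1$ and $\alpha,\beta\in(\frac12,1]$. For all height functions $f,g$ and all $t\ge0$,
\begin{equation}\label{main}
\pp_f(h_t\le g)=\oint\frac{dz}{2\pi\I z}\,e^{t\mathsf e(z)}\,\cE_f(z)\,\cE_{-g}(z)\sum_{\substack{I\subseteq Y_+\\|I|\text{ even}}}\Pf(\cS_f)_I\,\Pf(\cS_{-g})_I\prod_{\eta\in I}\Lambda_t(\eta).
\end{equation}
The contour is any circle of regular points centered at $0$, and the subscript $I$ denotes a principal submatrix.
\end{thm}

\begin{rem}
\begin{enumerate}
\item The sum over $I$ is a single Pfaffian, whose square is $\det(1-\cS_f\Lambda_t\cS_{-g}\Lambda_t)$. Thus \eqref{main} has the same architecture as the formula on the line \cite{MQR}, with one scattering operator for each of the two curves.
\item The probabilities \eqref{main} determine the law of $h_t$. Taking for $g$ a minimum of functions $n_i+|x-x_i|$ gives the joint distribution function of the $h_t(x_i)$. A single such function with $x_1=0$ gives the law of the number of particles that have entered.
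\item The restriction on the rates is needed only for the walk to make sense. Theorem \ref{thm:all} gives a version of \eqref{main} for all $\alpha,\beta>0$ different from $\frac12$.
\item Up to a change of variables, $Z(y)=z$ is the equation which underlies \cite{LM,CN}. We will not use the Bethe ansatz, however, and no completeness statement is required.
\end{enumerate}
\end{rem}

For later use, note the effect of adding an even constant $r$ to $f$:
\begin{equation}\label{shift}
\cE_{f+r}=e^{r\gamma(z)}\cE_f,\qquad\cS_{f+r}(\eta,\eta')=T(\eta)^{r/2}\,T(\eta')^{r/2}\,\cS_f(\eta,\eta').
\end{equation}
Fourier inversion for $\gamma$, and the argument principle for $\mathsf e$, give
\begin{equation}\label{ge}
\gamma(z)=-\frac1{4\pi}\int_\rr\frac{\log(1-z/Z(\I k))}{1+k^2}\,dk,\qquad\mathsf e(z)=\frac1{8\pi}\int_\rr\log\big(1-z/Z(\I k)\big)\,dk.
\end{equation}

\begin{ex}[\bf One site]
Take $\ell=1$, $\alpha=\beta=1$, $f=(0,1)$ and $g=(0,-1)=-f$. As $z\to0$ the three points of $Y_+$ are $1-v_i$ with $2v_i^3\sim z$. One finds $\cS_f(\eta,\eta')\sim4(\eta-\eta')$ and $\Lambda_t(1-v_i)\sim-e^{-t/2}/(12v_i)$. The integrand in \eqref{main} therefore tends to
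\[1+\frac{e^{-t}}9\sum_{i<k}\frac{(v_i-v_k)^2}{v_iv_k}=1-e^{-t},\]
which is the probability that the particle has left.
\end{ex}

\begin{ex}[\bf Long times]
The proof will show that $\mathcal L\cE_\cdot(z)=\mathsf e(z)\cE_\cdot(z)$, and hence
\begin{equation}\label{eig}
\ee_f\,\cE_{h_t}(z)=e^{t\mathsf e(z)}\cE_f(z).
\end{equation}
By \eqref{shift}, $t^{-1}\log\ee_fe^{\gamma(z)h_t(0)}\to\mathsf e(z)$ for $z\in(-1,1)$. This is a parametric formula for the cumulants of the current, of the kind found in \cite{LM}.
\end{ex}

\subsection{The KPZ fixed point on an interval}\label{sec:fp}

Fix $A,B\in(0,\infty)$ and let
\[\ep=2/\ell,\qquad\alpha=\tfrac12(1+\ep^{1/2}A),\qquad\beta=\tfrac12(1+\ep^{1/2}B),\qquad t_\ep=2\ep^{-3/2}t.\]
This is the window in which both boundary parameters remain visible in the limit. The rescaled interface is
\[\fh^\ep_t(x)=\ep^{1/2}\big(h_{t_\ep}(\ell x)+t_\ep/2\big),\qquad x\in[0,1],\]
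with linear interpolation. As in \cite{MQR}, the state space is the set $\UC$ of upper semicontinuous functions $\ff:[0,1]\to[-\infty,\infty)$ which are not identically $-\infty$, with the topology of hypograph convergence. The sets $\{|\sup\ff|\le R\}$ are compact in $\UC$.

Each ingredient of \eqref{main} has a continuum counterpart. Time is now divided into \emph{legs} $[k+,(k+1)-]$, on which $\ff$ is read from left to right for even $k$ and from right to left for odd $k$. The process $X$ is a Brownian motion with diffusion coefficient $2$ on each leg. Between $k-$ and $k+$ it makes a jump with density $\frac C2e^{-C|u|}$, where $C=B$ for odd $k$ and $C=A$ for even $k$. Again $\sigma$ is the product of the signs of the jumps. Let
\[\phi_C(\zeta)=\frac{C\zeta}{C^2-\zeta^2},\qquad\mathbf Z(\zeta)=\frac{e^{-2\zeta^2}}{\phi_A(\zeta)\phi_B(\zeta)},\]
and let $\mathbf m_{s,u}(\zeta)$ be $e^{\zeta u-\zeta^2s}$ divided by one factor $\phi_C(\zeta)$ for each jump between times $0+$ and $s$. Let $\mathbf Y_+$ be the infinite set of roots of $\mathbf Z(\zeta)=z$ with positive real part. Write $\mathbf M_k$ for the value of $\sigma_s\mathbf m_{s,X_s}(\zeta)$ at the first time $s\ge k+$ at which $X_s\le\ff(s)$. Then put
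\begin{align*}
\cS_\ff(\zeta,\zeta')&=\int_\rr du\,\mathbf m_{2-,u}(\zeta')\,\ee_{0+,u}[\mathbf M_0-\mathbf M_1]-\int_\rr du\,\mathbf m_{1-,u}(\zeta')\,\ee_{1+,u}[\mathbf M_1-\mathbf M_2],\\
\cE_\ff(z)&=\exp\bigg(-\frac A4\sum_{k\ge1}\frac{z^k}k\,\ee_{0+,0}\Big[\sigma_{2k-}\operatorname{sgn}(X_{2k-})\,e^{-A|X_{2k-}|}\sup_{s\le2k-}\big(\ff(s)-X_s\big)\Big]\bigg),\\
\mathbf e(z)&=\frac1{4\pi}\int_\rr k^2\log\big(1-z/\mathbf Z(\I k)\big)\,dk.
\end{align*}
For $t>0$ and $\ff,-\fg\in\UC$, define
\begin{equation}\label{FP}
\mathbf F_t(\ff,\fg)=\oint\frac{dz}{2\pi\I z}\,e^{t\mathbf e(z)}\,\cE_\ff\,\cE_{-\fg}\sum_{\substack{I\subset\mathbf Y_+\\|I|\text{ even}}}\Pf(\cS_\ff)_I\,\Pf(\cS_{-\fg})_I\prod_{\zeta\in I}\frac{e^{t\zeta^3/3}}{\phi_A(\zeta)\mathbf Z'(\zeta)}.
\end{equation}
The contour is a circle of radius less than $1$ which avoids the finitely many critical values of $\mathbf Z$.

\begin{thm}\label{thm:fp}
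Let $A,B\in(0,\infty)$. The series in \eqref{FP} converges absolutely, and there is a Markov process $\fh_t$ on $\UC$ with transition probabilities
\[\pp_\ff(\fh_t\le\fg)=\mathbf F_t(\ff,\fg).\]
If the deterministic initial data $\fh^\ep_0$ converge to $\ff$ in $\UC$, then for any $0<t_1<\dots<t_k$ the vector $(\fh^\ep_{t_1},\dots,\fh^\ep_{t_k})$ converges in distribution in $\UC^k$ to $(\fh_{t_1},\dots,\fh_{t_k})$.
\end{thm}

Narrow wedge, flat and Brownian initial data are all covered, the last by conditioning. We do not take the limit when $A$ or $B$ is nonpositive or infinite. The exact formulas are still available there, but the walk would need other estimates. Nor do we study the regularity of the paths of $\fh$.

\section{Proofs of the results from Section \ref{sec:exact}}

We will check that the right hand side of \eqref{main} solves the backward equation with the correct initial condition. This strategy was used on the line in \cite{NQR}, where a flip of the interface is a rank one perturbation. Here a flip is seen twice by the walk, and the two effects will be shown to be equal. Throughout, $z$ is regular unless stated otherwise.

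\subsection{The frame of a height function}

Let $V$ be the space of functions on $Y$. Rational functions of $y$ are viewed as elements of $V$ by restriction, and $y$ also denotes the multiplication operator. The function $\varpi=1/(\varphi_aZ')$ is even, so
\[\langle v,w\rangle=\sum_{y\in Y}\varpi(y)\,v(y)\,w(-y)\]
is a nondegenerate symmetric form, for which $y$ is antisymmetric. We call a subspace \emph{Lagrangian} if it is isotropic of dimension $\ell+2$. From the definition of the waves,
\begin{equation}\label{mirror}
m_{j,n}(-y)\,m_{j^*,n}(y)=\pm Z(y)\varphi_a(y),
\end{equation}
with the plus sign exactly when $j$ is congruent to one of $0,\dots,\ell$.

Fix $f$ and write $\mu_j=m_{j,f(j)}$. To step $j$ we attach the vectors
\[e^s_j=\frac{\mu_{j+1}}{c_j+sy},\]
where $s=f(j+1)-f(j)$ if the step is simple, and $s$ takes both values $\pm$ if it is a jump. Then $e^s_{j+L}=ze^s_j$ and
\begin{equation}\label{chain}
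(c_j+sy)e^s_j=\mu_{j+1},\qquad\mu_j=\begin{cases}e^s_j&\text{on simple steps},\\ \frac12c_j(1+c_j)(e^-_j-e^+_j)&\text{on jumps}.\end{cases}
\end{equation}
The $2\ell+4$ vectors with $0\le j<L$ form the \emph{frame} of $f$. Let $W_f$ be the span of the $e^+_j$ and $\wt W_f$ the span of the $e^-_j$. The mirror image of step $k$ is step $k^\circ=2\ell-k$.

\begin{lem}\label{lem:gram}
$\langle e^s_j,e^{s'}_k\rangle\neq0$ if and only if $j\equiv k^\circ$ mod $L$ and $s'=-s$. In particular the frame is a basis, and $W_f$ and $\wt W_f$ are Lagrangian.
\end{lem}

\begin{proof}
Shifting $k$ by a period only produces a power of $z$, so assume $k^\circ\le j<k^\circ+L$. By \eqref{mirror},
\[\langle e^s_j,e^{s'}_k\rangle=\pm\sum_{y\in Y}\operatorname{Res}\frac{ZQ}{Z-z},\qquad Q=\frac{\mu_{j+1}}{\mu_{k^\circ}(c_j+sy)(c_k-s'y)}.\]
Note that $Z$ has a double pole at $0$ and degree $2\ell+2$ at infinity.

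If $j>k^\circ$, write $Q$ as a product over the steps $k^\circ,\dots,j$. Each factor is a Laurent polynomial. The first and last have degree $0$ at infinity, the others have degree $1$, and only jumps contribute a pole at $0$, which is simple. So $Q$ has degree at most $2\ell$ and a pole of order at most $2$. The sum equals $z\sum_Y\operatorname{Res}Q/(Z-z)$. This vanishes, since $Q/(Z-z)$ has no poles off $Y$ and is $O(y^{-2})$ at infinity.

If $j=k^\circ$, the sum is the coefficient of $1/y$ in $Q$ at infinity minus the residue of $Q$ at $0$. On a simple step $s'=-s$ and $Q=1/(1+sy)$, which gives $s$. On a jump with parameter $c$, the function $c(1+c)Q$ equals $1/y$ if $s'=s$ and $(c-sy)/(y(c+sy))$ if $s'=-s$. These give $0$ and $-2$.
\end{proof}

\subsection{The effect of one flip}

Let $x$ be a local maximum of $f$. We define $w_1,w_2\in W_f$ and $\xi_1,\xi_2\in\wt W_f$, and record the vectors $\hat e$ in the frame of $f^x$ which differ from those of $f$. All formulas follow by direct substitution.

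If $0<x<\ell$, let $j_1=x$ and $j_2=x^*$. Put $w_i=e^+_{j_i-1}$ and $\xi_i=\frac12e^-_{j_i}$. Then
\begin{equation}\label{bulk}
\hat e^-_{j_i-1}=w_i,\qquad\hat e^+_{j_i}=2(w_i-\xi_i).
\end{equation}
If $x=\ell$ or $x=0$, let $j=\ell$ or $j=2\ell+1$ respectively, and $c=c_j$. Put
\[w_1=e^+_{j-1},\qquad\xi_1=\tfrac c2e^-_j,\qquad w_2=e^+_j,\qquad\xi_2=\tfrac1{1+c}e^-_{j+1}.\]
Then
\begin{equation}\label{bdry}
\begin{gathered}
\hat e^-_{j-1}=w_1,\qquad\hat e^+_j=-\tfrac2c(w_1-\xi_1),\qquad\hat e^-_j=w_2+\tfrac{2(1-c)}{c(1+c)}w_1,\\
\hat e^+_{j+1}=(1+c)(w_2-\xi_2)+(c-1)\hat e^+_j.
\end{gathered}
\end{equation}
In every case $W_{f^x}$ is obtained from $W_f$ by replacing $w_i$ with $w_i-\xi_i$. By Lemma \ref{lem:gram}, $\xi_1$ is orthogonal to all basis vectors of $W_f$ except $w_2$, and $\xi_2$ to all except $w_1$.

For a Lagrangian $U$ with a fixed basis, let $[W_f,U]$ be the determinant of the vectors $e^+_j$, $0\le j<L$, followed by that basis. If $V=W_f\oplus U$, let $\theta_x(U)$ be the coefficient of $w_1$ in the projection of $\xi_1$ onto $W_f$ along $U$. Set
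\[\lambda_0=\frac{2(1+a)}{az},\qquad\lambda_\ell=\frac{2(1+b)}b,\qquad\lambda_x=4\ \text{ otherwise}.\]

\begin{lem}\label{lem:flip}
Suppose $V=W_f\oplus U$ with $U$ Lagrangian. Then
\begin{gather}
[W_{f^x},U]=\pm\lambda_x\big(1-\theta_x(U)\big)^2\,[W_f,U],\label{flip}\\
\frac d{dt}\Big|_{t=0}\log\,[e^{-ty/2}W_f,U]=\frac{\ell+a+b}2-2\sum_xr_x\theta_x(U).\label{flow}
\end{gather}
The sign depends only on $f$ and $x$, and the sum is over the local maxima of $f$.
\end{lem}

\begin{proof}
Let $\pi$ be the projection onto $W_f$ along $U$, and $C_{ik}$ the coefficient of $w_k$ in $\pi\xi_i$. The vectors $\xi_i-\pi\xi_i$ lie in $U$, so
\[\langle\xi_i,\pi\xi_k\rangle+\langle\pi\xi_i,\xi_k\rangle=0.\]
For $i=k$ this gives $C_{12}=C_{21}=0$. For $i\ne k$ it gives $C_{22}\langle\xi_1,w_2\rangle+C_{11}\langle w_1,\xi_2\rangle=0$. Since $W_{f^x}$ is isotropic, $\langle\xi_1,w_2\rangle+\langle w_1,\xi_2\rangle=0$. Hence $C_{11}=C_{22}=\theta_x(U)$.

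Replacing $w_i$ by $w_i-\xi_i$ therefore multiplies the determinant by $(1-\theta_x)^2$. The factor $\lambda_x$ is read from \eqref{bulk} and \eqref{bdry}, using $\hat e^+_0=z^{-1}\hat e^+_L$ when $x=0$. This proves \eqref{flip}.

For \eqref{flow} use $-ye^+_j=c_je^+_j-\mu_{j+1}$. The $c_j$ over the basis of $W_f$ add up to $\ell+a+b$. By \eqref{chain}, $\mu_{j+1}$ is a multiple of a different basis vector of $W_f$, unless $e^+_j$ is one of the vectors $w_i$ of a local maximum $x$. In that case it is $2r_x\xi_i$ plus such a multiple; here we use $1+a=2\alpha$ and $1+b=2\beta$. So each local maximum contributes $-\frac12\cdot2r_x(C_{11}+C_{22})$ to the logarithmic derivative.
\end{proof}

\subsection{Running the walk until it hits the profile}

Let $f\le g$, where $g$ is a height function or $+\infty$, and let $D(f,g)=\{(j,n):f(j)<n\le g(j)\}$. The \emph{weight} of a path is its probability, times its sign, times a factor $z$ for each step congruent to $2\ell+1$. Let $V_+$ be the Lagrangian of functions supported on $Y_+$. Set $U(g)=\wt W_g$ for finite $g$, and $U(\infty)=V_+$.

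For a local maximum $x$ of $f$, let $P_x$ be the point $(j,f(j))$ at which the step carrying $w_1$ ends. Thus $m_{P_x}=(1+y)w_1$. Let $\vartheta_x(f,g)$ be the total weight of the paths from $P_x$ to its later translates by multiples of $L$ which stay in $D(f,g)$ in between. Clearly $|\vartheta_x|\le|z|$.

\begin{lem}\label{lem:hit}
We have $V=W_f\oplus U(g)$ and $\theta_x(U(g))=\vartheta_x(f,g)$.
\end{lem}

\begin{proof}
Start from $P=(j,n)\in D(f,g)$, and write $m_P$ as the signed average of the waves at time $j+1$. On a jump, we replace the two geometric tails which leave the domain by their closed forms. The result is an identity of rational functions. The relevant closed forms are
\[\frac1{1-\varrho T^{-1}}=\frac{(1+c)(1+y)}{2(c+y)},\qquad\frac T{1-\varrho T}=\frac{(1+c)(1+y)}{2(c-y)}.\]
They show that an exit below $f$ contributes a scalar multiple of $(1+y)e^+_j$, and an exit above $g$ contributes an element of $(1+y)\wt W_g$. The same is true on simple steps, since the walk can only land on $f$ during an up-step of $f$, and can only pass $g$ during a down-step of $g$. When $g=\infty$ we use the identity only on $-Y_+$, where $|T|<1$ and the upward sums converge.

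Now iterate. The paths still in the domain after $k$ periods contribute $O(|z|^k)$. We obtain
\begin{equation}\label{dec}
m_P\in(1+y)\big(w_P+U(g)\big),\qquad w_P=\sum_j\pi_j(P)\,e^+_j.
\end{equation}
The $\pi_j(P)$ are scalars, and for a simple step $j$, $\pi_j(P)$ is the weight of the paths which exit through $f$ at that step or one of its translates.

For $g=\infty$, the functions $m_{0,n}=T^{n/2}$ with $n>f(0)$ span all functions on $-Y_+$. So \eqref{dec} shows that $W_f+V_+=V$.

Next, $(1+y)\xi_1$ is exactly the part of the one-step average for $m_{P_x}$ which comes from moving up. On a simple step this is immediate, and on a jump it follows from the second closed form. Applying \eqref{dec} to each term gives $\theta_x(U(g))=\vartheta_x(f,g)$ whenever $V=W_f\oplus U(g)$. For finite $g$ this splitting holds when $f=g$. It is inherited under flips by \eqref{flip}, because $|\vartheta_x|<1$.
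\end{proof}

Give $w\in V$ the coordinates $w_+=(w(\eta))_{\eta\in Y_+}$ and $w_-=(\varpi(\eta)w(-\eta))_{\eta\in Y_+}$, so that $\langle v,w\rangle=v_+\cdot w_-+v_-\cdot w_+$. By Lemmas \ref{lem:gram} and \ref{lem:hit}, $W_f=\{w_+=R_fw_-\}$ for an antisymmetric matrix $R_f$.

\begin{lem}\label{lem:graph}
$\cS_f(\eta,\eta')=-\frac12(1+\eta)(1+\eta')R_f(\eta,\eta')$.
\end{lem}

\begin{proof}
Fix $\eta\in Y_+$ and let $\chi_j(n)=\ee_{j,n}[M_j]$, which equals $m_{j,n}(\eta)$ for $n\le f(j)$. At $y=\eta$ the downward geometric sums converge to their closed forms. So for $P=(j,n)$ above $f$, the vector $(1+y)w_P$ in \eqref{dec}, with $g=\infty$, takes the value $\chi_j(n)$ at $\eta$. It agrees with $m_P$ on $-Y_+$. Since $w_P\in W_f$,
\begin{equation}\label{refl}
\chi_j(n)=\sum_{\eta'\in Y_+}\frac{1+\eta}{1-\eta'}\,R_f(\eta,\eta')\,\varpi(\eta')\,m_{j,n}(-\eta'),\qquad n>f(j).
\end{equation}
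In particular $\chi_j$ decays geometrically in both directions.

Let $\rho_0(n)$ and $\rho_1(n)$ be the two expectations in \eqref{S}. By the Markov property, $\rho_0$ is $\chi_0$ minus the signed average of $\chi_{\ell+1}$, and $\rho_1$ is $\chi_{\ell+1}$ minus the signed average of $\chi_L=z\chi_0$. For imaginary $y\ne0$ we may take Fourier transforms, and the sum telescopes:
\[\sum_n\frac{\rho_0(n)}{m_{0,n}(y)}+\sum_n\frac{\rho_1(n)}{m_{\ell+1,n}(y)}=\Big(1-\frac z{Z(y)}\Big)\sum_n\chi_0(n)\,T(y)^{-n/2}.\]
Both sides continue meromorphically to $\re y<0$, and we evaluate them at $y=-\eta'$. By \eqref{mirror}, the left side is $\cS_f(\eta,\eta')/(z\varphi_a(\eta'))$. On the right, the first factor vanishes with derivative $-Z'(\eta')/z$. Since $T'/T=2/(1-y^2)$, \eqref{refl} shows that the second factor has a simple pole with residue $\frac12(1+\eta)(1+\eta')R_f(\eta,\eta')\varpi(\eta')$. Comparing the two sides proves the lemma.
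\end{proof}

It remains to interpret $\cE_f$. For finite $g\ge f$, identify times modulo $L$ and let $K$ be the finite matrix of one-step weights on $D(f,g)$. Define
\[\cD(f,g)=\exp\big(\tfrac12\operatorname{tr}\log(1-K)\big).\]
This is holomorphic in $|z|<1$ and equals $1$ at $z=0$.

\begin{lem}\label{lem:loop}
We have $\cD(f^x,g)=(1-\vartheta_x(f,g))\cD(f,g)$ and $\cE_{f^x}=(1-\vartheta_x(f,\infty))\cE_f$. Moreover, $\cD(f,g)/(\cE_f\cE_{-g})\to1$ as $f$ is shifted to $-\infty$ or $g$ to $+\infty$.
\end{lem}

\begin{proof}
The domain $D(f^x,g)$ is $D(f,g)$ together with $P_x$ and its mirror image $P_x^*$. By Schur's formula, $\det(1-K)$ is multiplied by $\det(1-N)$, where $N$ is the $2\times2$ matrix of weights of the excursions between these two points through $D(f,g)$. Reversing a path and applying $j\mapsto j^*$ preserves its probability and its power of $z$, and changes the sign of every jump. A path from $P_x$ to $P_x$ has an even number of jumps, and is mapped to a path from $P_x^*$ to $P_x^*$. A path between $P_x$ and $P_x^*$ has an odd number, and is mapped to a path with the same endpoints. So $N$ is $\vartheta_x$ times the identity, which gives the first claim.

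Next expand the trace in loops, and count the even starting heights from which a given loop stays in the domain, as in Kac's work on Toeplitz determinants \cite{Kac}:
\[\log\cD(f,g)=-\frac14\sum_{k\ge1}\frac{z^k}k\,\ee_{0,0}\Big[\sigma_{kL}\big(\min_j(g(j)-S_j)-\max_j(f(j)-S_j)\big)_+;\,S_{kL}=0\Big].\]
The map $S\mapsto-S$ preserves $\sigma_{kL}$. So if the positive part is removed, this expression becomes $\log(\cE_f\cE_{-g})$. Dominated convergence gives the last claim. The second follows from the first by shifting $g$ to $+\infty$.
\end{proof}

\subsection{The backward equation}

For an antisymmetric matrix $H$ indexed by $Y_+$, let $U_H$ be the Lagrangian $\{w_-=Hw_+\}$, with the basis given by the coordinates $w_+$. Put
\[\Phi_f(H)=\cE_f\sum_{|I|\text{ even}}\Pf(R_f)_I\,\Pf H_I,\qquad H_t(\eta,\eta')=e^{-t\eta/2}H(\eta,\eta')e^{-t\eta'/2}.\]
Then $U_0=V_+$ and $e^{ty/2}U_H=U_{H_t}$. The square of the sum over $I$ is $\det(1-R_fH)$, by the classical expansion of the Pfaffian of a sum of two matrices. Hence
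\begin{equation}\label{square}
\Phi_f(H_t)^2=\cE_f^2\,e^{-\frac t2\sum_{Y_+}\eta}\;\frac{[e^{-ty/2}W_f,U_H]}{[W_f,V_+]}.
\end{equation}

\begin{prop}\label{prop:back}
If $\Phi_f(H)\ne0$, then $\Phi_{f^x}(H)=(1-\theta_x(U_H))\Phi_f(H)$. For every $H$, the function $G(t,f)=e^{t\mathsf e}\Phi_f(H_t)$ satisfies $\partial_tG=\mathcal LG$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:hit} and \ref{lem:loop}, $\cE_{f^x}=(1-\theta_x(V_+))\cE_f$. This is the first claim for $H=0$. Applying \eqref{flip} to both $U_H$ and $V_+$ in \eqref{square}, we get the first claim for general $H$ up to a sign. The sign is constant on the connected set $\{H:\Phi_f(H)\neq0\}$, which contains $0$.

Where $G(t,f)\ne0$, \eqref{square} and \eqref{flow} with $U=U_{H_t}$ give
\[\partial_t\log G=-\sum_xr_x\theta_x(U_{H_t})=\mathcal LG/G.\]
The identity $\partial_tG=\mathcal LG$ is polynomial in $H$, so it holds everywhere.
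\end{proof}

Since $m_{j,n}(-y)=\pm m_{j,-n}(y)$, the reflection $y\mapsto-y$ maps $\wt W_g$ onto $W_{-g}$. So $\wt W_g=U_H$ with $H=\varpi R_{-g}\varpi$. For this $H$, Lemma \ref{lem:graph} shows that the integrand of \eqref{main}, without $dz/(2\pi\I z)$, is
\[F_t(f,g;z)=e^{t\mathsf e}\,\cE_{-g}\,\Phi_f(H_t).\]
It does not depend on the ordering of the roots, so it is single-valued and holomorphic on the set of regular $z$.

\subsection{The initial condition}

Suppose first that $f\le g$. By Lemmas \ref{lem:hit} and \ref{lem:loop} and Proposition \ref{prop:back}, the ratio $F_0(f,g;z)/\cD(f,g)$ is unchanged when $f$ is flipped. A sequence of flips turns $f$ into $f-r$ for any even $r>0$. As $r\to\infty$ we have $\cS_{f-r}\to0$ by \eqref{shift}, and so the ratio tends to $1$ by Lemma \ref{lem:loop}. Therefore
\begin{equation}\label{ordered}
F_0(f,g;z)=\cD(f,g)\qquad\text{for }f\le g.
\end{equation}
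Its contour integral is $1$, and $F_0(g,g;z)=1$.

For arbitrary $f$ and $g$ we need to continue $F_t$ beyond the unit disc. Expand the $\ell+2$ vectors $e^{-ty/2}e^+_j$, built from $f$, in the frame of $g$. Let $\mathcal N_t(z)$ be the square matrix of their coefficients on the basis of $W_g$, and put
\begin{equation}\label{Delta}
\Delta_t(z)=e^{-t(\ell+a+b)/2}\prod_{x=0}^\ell\lambda_x^{(f(x)-g(x))/2}\;\det\mathcal N_t(z).
\end{equation}
In the frame of $g$, the operator $y$, the Gram matrix and the changes of frame are given by \eqref{chain}, the proof of Lemma \ref{lem:gram}, and \eqref{bulk}--\eqref{bdry}. Their entries are holomorphic, and the last two are invertible, on
\[\Omega=\{(a,b,z)\in\cc^3:\ ab(1+a)(1+b)z\ne0\}.\]
This defines $\Delta_t$ on all of $\Omega$.

\begin{lem}\label{lem:sq}
We have $F_t^2=\pm\Delta_t$. Near each point of $\Omega$, $\Delta_t$ is the square of a holomorphic function. Consequently $F_t$ extends holomorphically to $\cc\setminus\{0\}$.
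\end{lem}

\begin{proof}
By \eqref{flip} with $U=V_+$ and Lemma \ref{lem:loop}, $\cE_f^2/[W_f,V_+]$ equals $\pm\prod_x\lambda_x^{(f(x)-g(x))/2}$ times a quantity independent of $f$. Insert this in \eqref{square}, and fix the remaining constant by $F_0(g,g;z)=1$. This gives the first claim.

By analytic continuation, $e^{-ty/2}W_f$ is a holomorphic family of Lagrangians on $\Omega$, with a holomorphic basis. Any Lagrangian is a graph over some coordinate Lagrangian, that is, over the span of one vector from each dual pair in the frame of $g$. The same choice works at nearby points. After the frame is rescaled by nonvanishing holomorphic factors, the graph is given by an antisymmetric matrix. Then $\det\mathcal N_t$ is a nonvanishing holomorphic function times a principal minor of that matrix. Such a minor is the square of a Pfaffian, or is zero.

It follows that $F_t$ continues along every path in $\cc\setminus\{0\}$. It has no monodromy, because it is single-valued on a circle around $0$.
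\end{proof}

\begin{lem}\label{lem:zero}
If $f\not\le g$, then $\oint F_0(f,g;z)\,\frac{dz}z=0$.
\end{lem}

\begin{proof}
Choose $x_0\in\{0,\dots,\ell\}$ with $g(x_0)<f(x_0)$. By \eqref{bulk} and \eqref{bdry}, a flip or its inverse expresses the new vectors of step $j$ through old vectors of steps $k\le j$, with coefficients independent of $z$. The same is then true of the passage from $g$ to $f$.

Let $\mathcal N'$ be defined like $\mathcal N_0$, but with both frames indexed by the steps $x_0\le j<x_0+L$. Since $e^s_{k-L}=z^{-1}e^s_k$, the entries of $\mathcal N'$ are polynomials in $1/z$. The change of indexing multiplies $\frac12(x_0+f(x_0)-f(0))$ basis vectors of $W_f$ by $z$, and similarly for $g$. Combining this with the factor $\lambda_0$ in \eqref{Delta}, we get
\[\Delta_0(z)=\text{const}\cdot z^{(g(x_0)-f(x_0))/2}\det\mathcal N'.\]
So $F_0$ is holomorphic on $\cc\setminus\{0\}$ and tends to $0$ at infinity. Now enlarge the contour.
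\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $G(t,f)$ be the right hand side of \eqref{main}. It solves $\partial_tG=\mathcal LG$ by Proposition \ref{prop:back}, and $G(0,f)=\mathbf 1_{f\le g}$ by \eqref{ordered} and Lemma \ref{lem:zero}. There are finitely many height functions up to shifts, so \eqref{shift} gives $|G(s,f)|\le C^{1+|f(0)|}$ for $s\le t$. The number of flips up to time $t$ is dominated by a Poisson variable. Hence $G(t-s,h_s)$ is a martingale, and \eqref{main} follows.
\end{proof}

The same argument with $H=0$ proves \eqref{eig} for regular $z$, and then for all $|z|<1$ by continuity.

\section{Passing to the KPZ limit}

In this section we prove Theorem \ref{thm:fp}. We keep the scaling of Section \ref{sec:fp}, so $a=\ep^{1/2}A$ and $b=\ep^{1/2}B$, and we write $\eta=\ep^{1/2}\zeta$. Fix $t>0$ and a circle as in \eqref{FP}. Let $r_\ep$ be an even integer within distance $1$ of $t_\ep/2$. The constants $c,C>0$ do not depend on $\ep$, on the root, or on the point $z$ of the circle.

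\begin{lem}\label{lem:roots}
For small $\ep$, the circle consists of regular points. The rescaled roots converge locally to the roots of $\mathbf Z=z$, and at most $CR^2$ of them lie in $|\zeta|\le R$, for every $R\ge1$. For all $\eta\in Y_+$,
\[|\zeta|\ge c,\qquad c\le\ep^{-1/2}\log|T(\eta)|\le C|\zeta|,\qquad\ep^{-1/2}\big|\Lambda_{t_\ep}(\eta)T(\eta)^{r_\ep/2}\big|\le Ce^{-c|\zeta|^3}.\]
Along a convergent sequence of roots, $\frac12\ep^{-1/2}\Lambda_{t_\ep}T^{r_\ep/2}\to e^{t\zeta^3/3}/(\phi_A(\zeta)\mathbf Z'(\zeta))$.
\end{lem}

\begin{proof}
The rescaled roots are the zeros of
\[(1-\ep\zeta^2)^\ell(A^2-\zeta^2)(B^2-\zeta^2)-zAB(1+a)(1+b)\zeta^2.\]
This function converges locally uniformly, is bounded by $Ce^{3|\zeta|^2}$, and equals $A^2B^2$ at $0$. Hurwitz's theorem and Jensen's formula give the convergence and the count. The limiting roots are simple and not imaginary. Also,
\begin{equation}\label{cubic}
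\big|e^{-t_\ep\eta/2}T^{r_\ep/2}\big|=\exp\Big(\ep^{-3/2}t\,\re(\operatorname{artanh}\eta-\eta)+O(\log|T|)\Big),
\end{equation}
and the same expansion without real parts gives the limit $e^{t\zeta^3/3}$. This proves all the claims for $|\zeta|\le R_0$, for any fixed $R_0$.

For $|\zeta|>R_0$ with $R_0$ large, the equation gives
\begin{equation}\label{lemn}
\ell\log|1-\eta^2|=-2\log|\zeta|+O(1).
\end{equation}
So $|1-\eta^2|\le1$, which implies $|\eta|\le\sqrt2$ and $\re\eta\ge|\eta|/\sqrt2$. Then \eqref{lemn} shows that $|1-\eta^2|\to1$ uniformly. The bounds on $\log|T|$ follow from $|T|^2=1+4\re\eta/|1-\eta|^2$. In
\[\frac{Z'}Z=-2\eta\Big(\frac\ell{1-\eta^2}+\frac1{a^2-\eta^2}+\frac1{b^2-\eta^2}+\frac1{\eta^2}\Big)\]
the first term dominates. Hence these roots are simple, and $\ep^{-1/2}/|\varphi_aZ'|\le C$.

By \eqref{cubic}, it remains to show that $\re(\operatorname{artanh}\eta-\eta)\le-c|\eta|^3$. If $|\eta|\le\delta$, then \eqref{lemn} gives
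\[|\re\eta^2|\le C|\eta|^2\big(\delta^2+|\zeta|^{-2}\log|\zeta|\big).\]
For small $\delta$ and large $R_0$, the argument of $\eta$ is thus close to $\pm\pi/4$, and the bound follows from the Taylor expansion. The roots with $|\eta|\ge\delta$ approach the curve $|1-\eta^2|=1$. On this curve, with $u=\re\eta>0$, we have $|\eta|^2\le2u^2$ and so
\[\re\operatorname{artanh}\eta=\log|1+\eta|\le\tfrac12\log(1+2u+2u^2)<u.\]
Compactness finishes the proof.
\end{proof}

\begin{lem}\label{lem:conv}
Suppose $\ep^{1/2}f_\ep(\ell\,\cdot)\to\ff$ in $\UC$. Then $\cE_{f_\ep}\to\cE_\ff$ uniformly on the circle, and $2\ep^{1/2}\cS_{f_\ep}\to\cS_\ff$ along convergent sequences of roots. Moreover,
\[\ep^{1/2}|\cS_{f_\ep}(\eta,\eta')|\le e^{C(1+|\zeta|^2+|\zeta'|^2)}.\]
\end{lem}

\begin{proof}
By Donsker's theorem we may couple the walks so that, almost surely, $\ep^{1/2}S$ converges to $X$ uniformly on each leg, and the jumps converge together with their signs. Hypograph convergence then implies that the rescaled maximum of $f_\ep-S$ over each leg converges to the supremum of $\ff-X$ over that leg.

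In \eqref{E}, integrate out the last step, which is a jump. Its signed probability of going from $n\approx\ep^{-1/2}u$ to $0$ is at most $a$ in modulus, and for $u\ne0$ it is asymptotic to $-\ep^{1/2}A\operatorname{sgn}(u)e^{-A|u|}$. We also have
\begin{equation}\label{osc}
\Big|\max_{j\le k'}(f(j)-S_j)-\max f\Big|\le\max_{j\le k'}|S_j|,\qquad\ep\,\ee_{0,0}\max_{j\le k'}S_j^2\le Ck,
\end{equation}
where $k'=kL-1$. So the $k$th expectation in \eqref{E} is $O(\sqrt k)$ and converges. This proves the first claim.

Now consider $\cS$. By Lemma \ref{lem:roots},
\[|m_{j,n}(\eta)|\le e^{C(1+|\zeta|^2)}\,|T(\eta)|^{n/2}\,|z|^{\lfloor j/L\rfloor}\qquad\text{for }j\ge0.\]
Since $\max f_\ep\le C\ep^{-1/2}$, this gives $|M_k|\le e^{C(1+|\zeta|^2)}$. Each difference in \eqref{S} vanishes unless the walk hits $f_\ep$ during its first leg. From height $n=\ep^{-1/2}u$ this has probability at most $e^{-(u-C)_+^2/4}$. Finally, $|T(\eta')|^{n/2}=e^{\nu u}$ with $c\le\nu\le C|\zeta'|$. Summing over $u\in2\ep^{1/2}\zz$, or a translate of it, proves the bound. It also provides a dominating function in $u$.

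It remains to check that $M_k\to\mathbf M_k$ almost surely, for almost every starting height $u$. Fix the increments of $X$. On each leg, the running supremum of $\ff-(X-u)$ is a monotone function which does not depend on $u$. For $u$ outside a countable set, this function reaches the level $u$ and exceeds it at the same time, and its final value is not $u$. For such $u$, hypograph convergence implies that the discrete hitting time eventually lies in the same leg as the limiting one, and converges to it. The hitting position then converges too, and so does the wave. If the limiting time is infinite, the factor $|z|^{\lfloor j/L\rfloor}$ makes $M_k$ tend to $0$. The sums in \eqref{S} are now Riemann sums with mesh $2\ep^{1/2}$, and dominated convergence applies.
\end{proof}

\begin{prop}\label{prop:lim}
Suppose $\ep^{1/2}f_\ep(\ell\,\cdot)\to\ff$ and $-\ep^{1/2}(g_\ep(\ell\,\cdot)+t_\ep/2)\to-\fg$ in $\UC$. Then $\pp_{f_\ep}(h_{t_\ep}\le g_\ep)\to\mathbf F_t(\ff,\fg)$.
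\end{prop}

\begin{proof}
Write $-g_\ep=\hat g_\ep+r_\ep$, so that Lemma \ref{lem:conv} applies to $\hat g_\ep$, and use \eqref{shift} in \eqref{main}. By \eqref{ge} we have $\gamma=O(\ep^{1/2})$, and
\begin{equation}\label{drift}
t_\ep\big(\mathsf e+\tfrac12\gamma\big)=\frac{t_\ep}{8\pi}\int_\rr\frac{k^2}{1+k^2}\log\big(1-z/Z(\I k)\big)\,dk\longrightarrow t\,\mathbf e(z).
\end{equation}
Here we substituted $k\mapsto\ep^{1/2}k$ and used $|1/Z(\I\ep^{1/2}k)|\le(1+2k^2/3)^{-3}$ for $\ell\ge3$.

In the sum over $I$, each root carries one factor $\Lambda_{t_\ep}T^{r_\ep/2}$ and, between the two Pfaffians, one power of $\cS$. The factors $2\ep^{1/2}$ in Lemmas \ref{lem:roots} and \ref{lem:conv} therefore cancel, and each term converges to its counterpart in \eqref{FP}. By Hadamard's inequality, the terms with $|I|=k$ have total modulus at most
\[\frac{k^{k/2}}{k!}\Big(\sum_{\eta\in Y_+}e^{C(1+|\zeta|^2)-c|\zeta|^3}\Big)^k.\]
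By the count in Lemma \ref{lem:roots}, the inner sum is bounded and has uniformly small tails. Dominated convergence proves the proposition, together with the absolute convergence of \eqref{FP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fp}]
We begin with tightness. Take $z=\pm\frac12$. By \eqref{osc} and the bound on the last step, $\log\cE_f=\gamma(z)\max f+O(1)$, uniformly in $f$ and $\ep$. Since $Z<0$ on the imaginary axis, $\ep^{-1/2}\gamma(z)$ converges to a nonzero limit whose sign is opposite to that of $z$. From \eqref{eig} and \eqref{drift},
\[\ee\exp\big(\ep^{-1/2}\gamma(\pm\tfrac12)\sup\fh^\ep_t\big)\le C.\]
So $\sup\fh^\ep_t$ is tight, and hence $\fh^\ep_t$ is tight in $\UC$.

Every element of $\UC$ is a limit of rescaled height functions. Proposition \ref{prop:lim} and a diagonal argument therefore show that $\mathbf F_t$ is jointly continuous in $(\ff,-\fg)\in\UC^2$.

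Let $\fh$ be a subsequential limit of $\fh^\ep_t$, and let $\fg$ be continuous. The map $\fh\mapsto\sup(\fh-\fg)$ is continuous on $\UC$. Approximating $\fg$ uniformly by rescaled height functions, we get for every $r\in\rr$
\[\pp(\fh<\fg+r)\le\mathbf F_t(\ff,\fg+r)\le\pp(\fh\le\fg+r).\]
By continuity in $r$, $\pp(\fh\le\fg)=\mathbf F_t(\ff,\fg)$. These events form a $\pi$-system which generates the Borel sets of $\UC$. So $\fh^\ep_t$ converges in law to a limit $\mathbf P_t(\ff,\cdot)$ that depends only on $\ff$. For general $-\fg\in\UC$, choose continuous functions $\fg_k\uparrow\fg$. Then $\{\fh<\fg\}\subseteq\bigcup_k\{\fh\le\fg_k\}\subseteq\{\fh\le\fg\}$, and the same argument in $r$ gives the formula.

The convergence holds for \emph{every} sequence $\fh^\ep_0\to\ff$. Consequently, for bounded continuous $\psi$ the function $\mathbf P_t\psi$ is continuous, and the discrete transition operators applied to $\psi$ converge to it along every convergent sequence of starting points. The Markov property of $h$, its invariance under vertical shifts, and induction on $k$ now give convergence of $(\fh^\ep_{t_1},\dots,\fh^\ep_{t_k})$ to the law built from the kernels $\mathbf P_{t_i-t_{i-1}}$. Taking $k=2$ gives the Chapman--Kolmogorov equations.
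\end{proof}

\appendix
\section{Other boundary rates}

When $\alpha$ or $\beta$ is below $\frac12$ the jumps of the walk are no longer summable. The frames still make sense, and so does the determinant \eqref{Delta}. If the roots are simple, Lemma \ref{lem:gram} gives its entries as finite sums over $Y$:
\[\mathcal N_t(j,k)=\frac{\langle e^{-ty/2}e^+_j(f),\,e^-_{k^\circ}(g)\rangle}{\langle e^+_k(g),\,e^-_{k^\circ}(g)\rangle}.\]

\begin{thm}\label{thm:all}
Let $\alpha,\beta>0$ be different from $\frac12$. For all height functions $f,g$ and all $t\ge0$, $\Delta_t$ is the square of a holomorphic function $\sqrt{\Delta_t}$ on $\cc\setminus\{0\}$, and
\[\pp_f(h_t\le g)=\bigg|\oint\frac{dz}{2\pi\I z}\sqrt{\Delta_t(z)}\bigg|.\]
\end{thm}

\begin{proof}
The probability extends to an entire function of $(\alpha,\beta)$, as one sees by expanding in the number of flips. For $a,b\in(0,1)$ it equals the contour integral of $F_t$, which is real analytic in $(a,b)$ and satisfies $F_t^2=\pm\Delta_t$. By Lemma \ref{lem:sq}, $F_t$ continues analytically along any path in the connected set $(\cc\setminus\{0,-1\})^2$ of parameters $(a,b)$. It remains single-valued in $z$ along the way. The identity persists under this continuation. At the end of the path $F_t$ is a square root of $\pm\Delta_t$, and the absolute value removes the resulting fourth root of unity.
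\end{proof}

The cases $\alpha=\frac12$ and $\beta=\frac12$ are obtained by taking a limit, since the probability is continuous in the rates.

\end{document}
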